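# A phase transition at dimension four for the optimal matching of Poisson processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among the invariant perfect matchings between two independent Poisson processes in $\mathbb R^d$, $d\ge3$, exactly one minimizes the mean squared edge length, and it is a factor. We determine how it reacts when the points in a bounded set are resampled without changing the difference between the sizes of the two colour classes there. For $d=3,4$, almost surely only finitely many points get new partners. For $d\ge5$, infinitely many do with positive probability, however small the set is. The proof describes the matching exactly, by the wired spanning forest of a random Laguerre tessellation. It also shows that the chain of reassignments caused by one extra point is a loop-erased random walk, with a Brownian scaling limit for $d\geq4$.

---

Let $\omega=(\omega_1,\omega_2)$ be a pair of independent Poisson processes of intensity 1 in $\mathbb R^d$, $d\ge3$. We call their points red and blue. A random perfect matching $m$ between them is *invariant* if the law of $(\omega,m)$ is preserved by translations. It is a *factor* if, in addition, $m$ is a function of $\omega$. Its *cost* is
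$$\mathbb E\sum_{x\in\omega_1\cap[0,1)^d}|x-m(x)|^2 .$$
Timár [T] constructed a factor matching whose edge length has the best possible tail, so in particular finite cost is attainable. His construction involves many arbitrary choices. Here we study the canonical matching, the one of minimal cost.

A factor is determined locally up to a small probability of error. We ask whether a stronger form of locality holds: if the configuration is changed in a bounded set, do all but finitely many points keep their partners? There is a counting obstruction, since the answer is no if the number of red points minus the number of blue points in the set changes. Our main result is that this is the only obstruction exactly when $d\le4$.

**Theorem 1.** *Let $d\ge3$. There is an almost surely unique invariant perfect matching $m_\omega$ of minimal cost, and it is a factor. Let $U$ be a nonempty bounded open set, and obtain $\omega'$ from $\omega$ by resampling both processes in $U$. Condition on*
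$$|\omega_1\cap U|-|\omega_2\cap U|=|\omega_1'\cap U|-|\omega_2'\cap U|. \tag{1}$$

*(i) If $d\in\{3,4\}$, then $m_\omega$ and $m_{\omega'}$ almost surely differ in finitely many pairs.*

*(ii) If $d\ge5$, then with positive probability they differ in infinitely many pairs.*

The systematic study of invariant Poisson matchings began with Holroyd, Pemantle, Peres and Schramm [HPPS]. For $d\ge 3$, Holroyd, Janson and Wästlund [HJW] constructed invariant matchings that no finite rearrangement can improve. For the quadratic cost there is no such matching in the plane [HMO]. When one of the two processes is replaced by Lebesgue measure, the optimizer is unique and is a factor, by Huesmann and Sturm [HS] and Huesmann [Hue]. See [HW] for the relation to costs in finite boxes. I know of no earlier result that decides, in any dimension $d\ge3$, whether a local change of the optimal matching stays finite. The question is analogous to that of the finiteness of critical droplets in spin glasses [NS].

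The closest earlier work concerns finite assignment problems. Simulations in [CFGMPS] found that planar excitations have the dimension of loop-erased random walk. Caracciolo, Sicuro and Sportiello [CSS] study spanning trees formed by optimal assignments and their conjectured relation to $\mathrm{SLE}_2$. As combinatorial objects such trees go back to the linkage trees of [SZ]. Xu [X] proved that the mean cost of matching independent points to fixed targets equals the mean cost of an allocation with Dirichlet masses. Lemma 8 below describes the tree and the masses jointly, and I make no claim of priority for that finite identity. The contribution here is its infinite-volume form and the phase transition, which comes from an analogue of Pemantle's theorem [P] for a degenerate and dependent random network.

**Definition 1.** A *Laguerre tessellation* consists of a locally finite set of *sites* $y\in\mathbb R^d$ and a finite convex function $\psi(x)=\max_y\,(x\cdot y-\psi^*(y))$, considered up to an additive constant. The *cell* $V_y$ is the set where the maximum is attained at $y$. We require that each cell is bounded and has volume $w_y>0$, and that each bounded set meets finitely many cells. Write $T=\nabla\psi$ for the map sending each cell to its site, and $D(x)=T(x)-x$.

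Two sites form an edge $e=\{y,z\}$ if the facet $F_e=V_y\cap V_z$ has positive $(d-1)$-dimensional measure $|F_e|$. We also write $e$ for the vector $\pm(z-y)$, which is orthogonal to $F_e$. The conductances
$$c_e=|F_e|/|e|$$
define a connected, locally finite network $G$. A random Laguerre tessellation is *admissible* if its law is translation invariant, its sites have intensity 1, and $\mathbb E|D(0)|^2<\infty$.

Random spanning trees and forests are always weighted by the product of the conductances. We write $\omega+a$ for $\omega$ with an extra red point at $a$.

**Theorem 2.** *Let $d\ge3$. Give the points of $\omega_2$ independent exponential marks $w_y$ of mean 1. The invariant allocation of volume $w_y$ to each $y\in\omega_2$ with least mean squared displacement is an admissible Laguerre tessellation. Let $\mathfrak F$ be the wired spanning forest of its network. Every tree of $\mathfrak F$ has one end, so each site $y$ has a unique ray $\gamma_y$ to infinity in $\mathfrak F$. For each $e\in\mathfrak F$ put an independent uniform red point on $F_e$.*

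*(a) The red points form a Poisson process $\omega_1$ of intensity 1, independent of $\omega_2$.*

*(b) The unique invariant matching of minimal cost, $m_\omega$, pairs each $y$ with the red point of the first edge of $\gamma_y$.*

*(c) For almost every $a$, if $\gamma_{T(a)}=(y_0,y_1,\dots)$, then $m_{\omega+a}$ pairs $y_0$ with $a$, pairs each $y_{k+1}$ with the former partner of $y_k$, and agrees with $m_\omega$ elsewhere.*

*(d) The forest $\mathfrak F$ is a single tree if $d\le4$, and has infinitely many trees if $d\ge5$.*

*(e) If $d\ge4$, then $\gamma_{T(0)}$ has a random time parametrization $\gamma(t)$ such that $(r^{-1}\gamma(r^2t))_{t\ge0}$ converges in law to Brownian motion as $r\to\infty$.*

The transition is also visible in the classical finite problem. Let $\mathbb T_n$ be the flat cubic torus of volume $n$.

**Corollary 3.** *Match $n$ red to $n$ blue independent uniform points of $\mathbb T_n$ so as to minimize the sum of squared distances. Fix $\epsilon>0$, displace one red point by an independent uniform vector of length at most $\epsilon$, and optimize again. The number of pairs that change converges in law to some $N\in\{1,2,\dots,\infty\}$. We have $\mathbb P(N=\infty)=0$ for $d=3,4$, and $0<\mathbb P(N=\infty)<1$ for $d\ge5$.*

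We use the following known results.

**Theorem 4** ([BLPS], [LPS], Hutchcroft [Hut]). *Let $G$ be a transient, connected, locally finite network. Its wired spanning forest is generated by Wilson's algorithm rooted at infinity, and is stochastically dominated by the free spanning forest. It is connected if independent random walks from any two vertices almost surely have infinitely many vertices in common. If $G$ is a unimodular random network, then almost surely every tree of the wired forest has one end.*

**Theorem 5** (see Goldman and Trevisan [GT]). *For $d\ge3$, the expected minimal sum of squared lengths of a perfect matching between two independent uniform samples of size $n$, in a cube of volume $n$, is at most $Cn$.*

The same bound follows on $\mathbb T_n$.

We first study the network of an arbitrary admissible tessellation. Write $\mathcal E(f)=\sum_e c_e(\nabla_ef)^2$ for the energy and $\mathrm{Cap}$ for the corresponding capacity. Let $h_A(y)$ be the probability that the network walk from $y$ hits $A$. Let $g(y,z)$ be the symmetric Green function, that is, the expected number of visits to $z$ divided by the total conductance at $z$. Let $\sigma_e$ be surface measure on $F_e$. Since $T$ jumps by $e$ across $F_e$, the Hessian of $\psi$ is the measure
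$$\nabla^2\psi=\sum_e\frac{e\otimes e}{|e|}\,\sigma_e. \tag{2}$$

**Lemma 6.** *An admissible tessellation has an equivariant $\frac12$-Lipschitz function $K\ge1$, with $K(x)=o(|x|)$, for which the following hold almost surely. For $\kappa\ge1$ let $S=S_\kappa$ be the set of sites with $K(y)\le\kappa$ and $w_y\ge1/\kappa$. The constants depend only on $d$ and $\kappa$.*

*(a) If $y\in S$, then $V_y\subset B(y,4\kappa)$. Hence $w_y\le C$ on $S$, and a ball of radius $r\ge1$ contains at most $Cr^d$ points of $S$.*

*(b) If $r\ge K(x)$, the set of sites in $B(x,r)$ has capacity at most $Cr^{d-2}$.*

*(c) The network is transient. For every finite $A$, every site $y$ and every $t>0$,*
$$\#\{z\in S:h_A(z)>t\}\le C\Big(\frac{\mathrm{Cap}(A)}t\Big)^{\frac d{d-2}},\qquad \#\{z\in S:g(y,z)>t\}\le Ct^{-\frac d{d-2}}.$$

**Proof.** Let $\delta(x)=\max\{|x-y|:x\in V_y\}$. If $x\in V_y$, convexity gives $(T(x')-y)\cdot(x'-x)\ge0$ for almost every $x'$. Let $v$ be the direction of $y-x$. For $x'\in B(x+\rho v/2,\rho/4)$ the inequality implies $|y-x|\le4\rho+4|D(x')|$. Averaging over $x'$,
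$$\delta(x)\le4\rho+C\rho^{-d}\int_{B(x,\rho)}|D| .$$
For $\rho=\epsilon|x|$ the last term stays bounded as $|x|\to\infty$, by the ergodic theorem. So $\delta(x)=o(|x|)$. Define
$$K(x)=\sup_{x'}\big(1+\delta(x')-|x-x'|/2\big).$$
This function is $\frac12$-Lipschitz and $o(|x|)$. If $r\ge K(x)$ and $x'\in V_y$, then $|x'-y|\le r+|x'-x|/2$. Therefore
$$x'\in B(x,r)\Rightarrow y\in B(x,3r),\qquad y\in B(x,r)\Rightarrow x'\in B(x,4r). \tag{3}$$
This proves (a).

For (b), take a $1/r$-Lipschitz function equal to 1 on $B(x,r)$ and to 0 outside $B(x,2r)$, and restrict it to the sites. By (3), every edge that contributes to its energy has its facet in $B(x,8r)$. By (2), the energy is at most $r^{-2}\Delta\psi(B(x,8r))$. On $B(x,9r)$ we have $|\nabla\psi(\cdot)-x|\le27r$, so integration by parts bounds this by $Cr^{d-2}$.

For (c), let $f$ be finitely supported and put $u=f\circ T$. The measure $\mathsf e=\sum_e(\nabla_ef)^2|e|^{-1}\sigma_e$ has total mass $\mathcal E(f)$. We claim that for $B=B(x,r)$ with $r\ge K(x)$, and $u_B$ the mean of $u$ on $B$,
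$$\int_B|u-u_B|^2\le Cr^2\,\mathsf e(B). \tag{4}$$
The argument is adapted from finite volume schemes [EGH]. A generic segment $[x',x'+\theta]\subset B$ crosses facets $F_{e_1},\dots,F_{e_k}$. Orient each $e_i$ from the earlier site to the later one. Then $e_i\cdot\theta>0$, and by (3)
$$\sum_i e_i\cdot\theta=(T(x'+\theta)-T(x'))\cdot\theta\le12r^2 .$$
By Cauchy–Schwarz,
$$|u(x'+\theta)-u(x')|^2\le12r^2\sum_i\frac{(\nabla_{e_i}f)^2}{e_i\cdot\theta}.$$
For fixed $\theta$, the points $x'$ whose segment crosses $F_e\cap B$ form a set of volume $\sigma_e(B)|e\cdot\theta|/|e|$. Integrating over $x'$ and then over $|\theta|\le2r$ gives (4).

Now let $y\in S$ and $r_j=2^{j+2}\kappa$, $j\ge0$. By (a) and (4) we can compare $f(y)$ with the mean of $u$ on $B(y,r_0)$, and then compare the means on consecutive balls. These means tend to 0, so
$$|f(y)|\le C\sum_j\big(r_j^{2-d}\,\mathsf e(B(y,r_j))\big)^{1/2}.$$
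We finish as in Hedberg's proof of the Sobolev inequality. With $M(y)=\sup_jr_j^{-d}\mathsf e(B(y,r_j))$,
$$|f(y)|\le C\sum_j\min\big\{r_jM(y)^{1/2},\,r_j^{1-d/2}\mathcal E(f)^{1/2}\big\}\le CM(y)^{\frac{d-2}{2d}}\mathcal E(f)^{\frac1d}.$$
The uncentred maximal function of $\mathsf e$ is at least $cM(y)$ on $V_y$, which has volume at least $1/\kappa$. The Hardy–Littlewood inequality thus gives $\#\{y\in S:M(y)\ge\lambda\}\le C\mathcal E(f)/\lambda$. Hence
$$\#\{y\in S:|f(y)|\ge t\}\le C\big(\mathcal E(f)/t^2\big)^{\frac d{d-2}}. \tag{5}$$
Every site lies in $S_\kappa$ for large $\kappa$, so (5) implies transience.

For the walk killed outside a finite set, we have $\mathcal E(h_A\wedge t)\le\mathcal E(h_A,h_A\wedge t)\le t\,\mathrm{Cap}(A)$, and likewise $\mathcal E(g(y,\cdot)\wedge t)\le t$. Apply (5) to these truncations and exhaust $G$ by finite sets. $\square$

**Proposition 7.** *For an admissible tessellation, the free and wired spanning forests have the same law, and all their trees have one end. If the tessellation is also ergodic, then statements (d) and (e) of Theorem 2 hold for it.*

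**Proof.** The Palm version of $G$ is unimodular [AL], and it is transient. So the wired forest has one-ended trees. Each site then has one outgoing edge, and the edges have intensity 1. In any invariant forest the edges have intensity at most 1, as one sees by counting the edges with both ends in a large cube. The free forest dominates the wired one, so their laws agree.

From now on assume ergodicity. Let $X$ be the continuous-time walk that starts at $o=T(0)$ and jumps from $y$ to $z$ at rate $c_{yz}/w_y$. The divergence theorem on $V_y$ gives $\sum_zc_{yz}(z-y)=0$, so $X$ is a local martingale, as in [BG]. Its covariance rate at $y$ is
$$\Sigma(y)=w_y^{-1}\sum_zc_{yz}(z-y)\otimes(z-y).$$
Since $\mathbb ET(x)-x$ is constant, $\nabla^2\psi$ has intensity $I$. By (2) and mass transport, $\mathbb E\Sigma(o)=2I$.

The walk is reversible with respect to $w$. By mass transport, the law of the environment seen from $X_t$, restricted to non-explosion by time $t$, is therefore dominated by its law at time 0. So the expected quadratic variation by time $t$ is at most $2dt$, and
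$$\mathbb E\sup_{s\le t}|X_s-X_0|^2\le8dt. \tag{6}$$
Bounded sets contain finitely many sites, so there is no explosion. Thus the environment seen from $X_t$ is stationary. It is ergodic because $G$ is connected and the tessellation is ergodic.

*Dimensions $d\ge5$.* For $x\in\mathbb R^d$ let $A_x$ be the set of sites in $B(x,K(x))$. Since $d/(d-2)<2$, Lemma 6 gives
$$\sum_{y\in S}h_{A_x}(y)^2\le C\,\mathrm{Cap}(A_x)^{\frac d{d-2}}\int_0^1t^{1-\frac d{d-2}}\,dt\le CK(x)^d .$$
Put $H(y)=\int h_{A_x}(y)^2K(x)^{-d}\,dx$. By mass transport,
$$\mathbb E\sum_{y\in S\cap[0,1)^d}H(y)=\mathbb E\Big[K(0)^{-d}\sum_{y\in S}h_{A_0}(y)^2\Big]\le C.$$
As $\kappa$ is arbitrary, almost surely $H(y)<\infty$ for every site $y$.

For two independent walks from $y$, the integral of $K^{-d}$ over $\{x:\text{both walks hit }A_x\}$ has mean $H(y)$, so it is finite. If both walks visit $z$, this set contains $B(z,K(z)/2)$, and that ball contributes at least a positive constant. Since $K(z)=o(|z|)$, infinitely many common sites would give infinitely many disjoint such balls. So the walks have finitely many sites in common.

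It follows that $k$ independent walks from $y$ are pairwise disjoint after some time. Hence there are $k$ starting sites from which independent walks are pairwise disjoint with probability arbitrarily close to 1. By Wilson's algorithm there are at least $k$ trees, for every $k$.

*Dimensions $d=3,4$.* Fix $\kappa$ with $\mathbb P(o\in S)\ge0.9$. By Lemma 6(c), for any site $y$,
$$\text{the $k$th largest value of $g(y,\cdot)$ on $S$ is at most }Ck^{-(d-2)/d}. \tag{7}$$
Write $S(r)=S\cap B(o,r)$. Put $\beta(r)=r$ if $d=3$, and $\beta(r)=\log r$ if $d=4$. By (7) and Lemma 6(a), for all $y$ and $r\ge2$,
$$\sum_{z\in S(r)}g(y,z)\le Cr^2,\qquad\sum_{z\in S(r)}g(y,z)^2\le C\beta(r). \tag{8}$$

Stationarity and (6) give $\mathbb P(X_t\in S(r))\ge\frac12$ for $t\le cr^2$. The expected time spent at $z$ is $w_zg(o,z)$, and $w_z\le C$ on $S$. So $\mathbb E\sum_{S(r)}g(o,z)\ge cr^2$. Together with the first bound in (8), this shows that for a large constant $L$ the annulus $S(L^{j+1})\setminus S(L^j)$ contributes at least $cL^{2j}$. Applying Cauchy–Schwarz in each annulus and summing, we get for large $r$
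$$\mathbb E\sum_{z\in S(r)}g(o,z)^2\ge c\beta(r). \tag{9}$$

Take two independent walks from $o$. Let $\ell(z),\ell'(z)$ be their total times at $z$, divided by $w_z$, and put $I_r=\sum_{z\in S(r)}\ell(z)\ell'(z)$. By (9), $\mathbb EI_r\ge c\beta(r)$. By the Markov property and (8),
$$\mathbb EI_r^2=\mathbb E\sum_{z,z'\in S(r)}\big(g(o,z)+g(o,z')\big)^2g(z,z')^2\le C\beta(r)^2 .$$
The Paley–Zygmund inequality shows that $I_r\to\infty$ with positive probability. On this event the walks have infinitely many common sites.

To get probability one we use the entropy argument for the Liouville property (compare [BC]). Let $\mathsf H(t)$ be the mean entropy of $X_t$ given the tessellation. Comparison with the probability measure on sites proportional to $(1+|z|)^{-d-1}$, together with (6), gives $\mathsf H(t)\le C\log(2+t)$. By stationarity, the mean conditional mutual information of $X_1$ and $X_t$ is $\mathsf H(t)-\mathsf H(t-1)$, which tends to 0 along a subsequence. By Pinsker's inequality, almost surely every bounded harmonic function $h$ has $h(X_1)=h(o)$. As $X_1$ can be any site, $h$ is constant.

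The probability that independent walks from $y$ and $y'$ have infinitely many common sites is harmonic in each variable, so it is constant. It is 0 or 1 by Lévy's zero–one law, and it is almost surely 1 by ergodicity. Theorem 4 now shows that the forest is connected.

*The scaling limit.* The invariance principle for martingales with stationary ergodic increments shows that $r^{-1}X_{r^2t}$ converges in law to Brownian motion with covariance $2I$. We also need
$$\lim_{\lambda\to\infty}\limsup_{\rho\to\infty}\ \mathbb P\big(X\text{ visits }B(0,\rho)\text{ after time }\lambda\rho^2\big)=0. \tag{10}$$
Choose $\kappa$ as above, let $\rho\ge K(0)$, and let $A$ be the set of sites in $B(0,\rho)$. By Lemma 6, at most $C_\epsilon\rho^d$ sites of $S$ have $h_A>\epsilon$. By (7), which holds for all $d\ge3$, the expected total time spent at these sites is at most $C_\epsilon\rho^2$. By the ergodic theorem, with probability $1-o(1)$ the walk spends at least half of $[0,\lambda\rho^2]$ in $S$. So, with probability at least $1-C_\epsilon/\lambda-o(1)$, it visits a site with $h_A\le\epsilon$ during that interval. The strong Markov property gives (10).

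By Wilson's algorithm we may take $\gamma_o=(y_0,y_1,\dots)$ to be the loop erasure of $X$. Let $\tau_0=0$, let $\tau_{k+1}$ be the time when $X$ leaves $y_k$ for the last time, and set $\gamma(t)=y_k$ on $[\tau_k,\tau_{k+1})$. The walk is at $y_k$ at both ends of this interval.

Fix $t_0$. By (6) and (10), if $\lambda$ is large, then with probability close to 1 all such intervals that start before $t_0r^2$ end before $\lambda r^2$. For $d\ge4$ Brownian motion has no double points, so the longest of them has length $o(r^2)$ in probability. Hence $\sup_{t\le t_0r^2}|\gamma(t)-X_t|=o(r)$ in probability, which proves (e). $\square$

We now turn to matchings, starting on the torus. Fix $n$ distinct blue points in $\mathbb T_n$ and lift them periodically to $\mathbb R^d$. For periodic weights $\chi$, let $V_y$ be the set of $x$ for which $y$ minimizes $\frac12|x-y|^2-\chi_y$. If all cells have positive volume, this is a Laguerre tessellation, and $D$ is the gradient of a periodic function. We use the quotient network, keeping multiple edges and discarding loops.

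**Lemma 8.** *Choose $w$ uniformly from the simplex $\{w_y>0,\ \sum_yw_y=n\}$. Almost surely there is exactly one such tessellation with cell volumes $w$. Choose a random spanning tree of its network, put an independent uniform red point on the facet of each tree edge, and list these points in random order. They are then $n-1$ independent uniform points of $\mathbb T_n$.*

*If a further red point $a\in V_y$ is added, an optimal matching pairs $a$ with $y$, and pairs each $z\ne y$ with the red point of the first edge of the tree path from $z$ to $y$.*

**Proof.** Fix one weight to be 0. Let $\Omega\subset\mathbb R^{n-1}$ be the open set of the remaining weights for which all cells have positive volume. By Kantorovich duality, $\chi\mapsto w$ maps $\Omega$ onto the simplex. Raising $\chi_y$ by $\epsilon$ moves the facet between $y$ and $z$ by $\epsilon/|y-z|$. So this map is $C^1$, and its derivative is the reduced Laplacian of the network (see [KMT]). By the matrix-tree theorem its Jacobian is $Z(\chi)=\sum_{\text{trees}}\prod_ec_e$. The area formula gives
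$$\int_\Omega Z(\chi)\,d\chi\ge\frac{n^{n-1}}{(n-1)!}, \tag{11}$$
with equality only if almost every $w$ has a single preimage.

Consider the measure
$$\nu(d\chi,dx_1,\dots,dx_{n-1})=d\chi\sum_{(e_1,\dots,e_{n-1})}\ \prod_k\frac{\sigma_{e_k}(dx_k)}{|e_k|},$$
where the sum is over spanning trees with an ordering of their edges. By (11), its mass is at least $n^{n-1}$.

Given such $(\chi,x)$ and a blue point $y$, orient the tree towards $y$ and pair each $z\ne y$ with the point on its outgoing edge. Each red point lies in the cell of its partner. So this matching minimizes the sum of $\frac12\operatorname{dist}(x_k,z)^2-\chi_z$ term by term, and it is an optimal matching to the blue points other than $y$. The same argument proves the last assertion of the lemma.

If $C_y$ is half the sum of squared lengths in this matching, then
$$C_y+\chi_y=\sum_k\min_z\Big(\tfrac12\operatorname{dist}(x_k,z)^2-\chi_z\Big)+\sum_z\chi_z$$
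does not depend on $y$. The numbers $C_y$ are functions of $x$, so $x$ determines $\chi$. Outside a $\nu$-null set it also determines the edges $e_k$.

Fix an ordered tree, with each edge $e_k=\{y,z\}$ specified by a pair of lifts. The differences $s_k=\chi_y-\chi_z$ are linear coordinates for $\chi$, with determinant $\pm1$. The facet $F_{e_k}$ lies in the hyperplane $\frac12|x-y|^2-\frac12|x-z|^2=s_k$. By the coarea formula, $ds_k$ times surface measure on this hyperplane, divided by $|e_k|$, is Lebesgue measure $dx_k$.

Thus the projection of $\nu$ to $x$ is Lebesgue measure restricted to a subset of $\mathbb T_n^{n-1}$, and its mass is at most $n^{n-1}$. So the subset has full measure, and equality holds in (11). After normalization, $\nu$ makes both $x$ and $w$ uniform, and it is the law described in the lemma. $\square$

From now on the blue points of $\mathbb T_n$ are independent and uniform. Let $\psi_n$ and $D_n$ belong to the tessellation of Lemma 8, whose law is translation invariant. If $a$ is uniform, then $|D_n(a)|$ is the length of a typical edge in the optimal matching of two uniform samples. Theorem 5 therefore gives
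$$\mathbb E|D_n(0)|^2\le C. \tag{12}$$
The next lemma rules out a drift in the limit. Let $\eta_r$ be the centred Gaussian density with covariance $r^2I$.

**Lemma 9.** *For all $n$ and all $r,\epsilon>0$,*
$$\mathbb P\big(|\eta_r*D_n(0)|>2\epsilon\big)\le C\epsilon^{-1}r^{-1}+C\epsilon^{-2}r^{2-d}.$$

**Proof.** On $\mathbb T_n$ let $\mu=\sum_yw_y\delta_y$. Define a vector measure $J$ by
$$\int f\cdot dJ=\int_0^1\!\!\int f(x+sD_n(x))\cdot D_n(x)\,dx\,ds .$$
Taking $f$ to be a gradient shows that $\operatorname{div}J=1-\mu$. Since $\|\nabla\eta_r\|_1\le C/r$, we also have $\|\eta_r*(J-D_n)\|_1\le Cr^{-1}\|D_n\|_2^2$.

Let $\Pi$ be the orthogonal projection onto gradients of periodic functions. Then
$$\eta_r*D_n=\Pi(\eta_r*J)+\Pi\big(\eta_r*(D_n-J)\big).$$
The Calderón–Zygmund operator $\Pi$ is of weak type $(1,1)$, and by scaling the constant does not depend on $n$. By (12) and invariance, the second term exceeds $\epsilon$ at the origin with probability at most $C/(\epsilon r)$.

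For the first term, $w$ is independent of the blue points, so $\mathbb E|\int e^{-ik\cdot x}d\mu|^2\le2n$ for every nonzero frequency $k\in2\pi n^{-1/d}\mathbb Z^d$. By Parseval's identity,
$$\mathbb E|\Pi(\eta_r*J)(0)|^2\le\frac2n\sum_{k\ne0}\frac{e^{-r^2|k|^2}}{|k|^2}\le Cr^{2-d}.$$
Chebyshev's inequality completes the proof. $\square$

The last lemma is an infinite-volume form of complementary slackness. The cost of an invariant coupling $\pi$ of two random measures is $\mathbb E\int_{[0,1)^d\times\mathbb R^d}|x-y|^2\,d\pi$.

**Lemma 10.** *Take an admissible tessellation for which $D(0)$ has mean zero given the invariant $\sigma$-field. Let $\lambda,\mu$ be random measures of intensity 1, with $\mu$ supported on the sites. Let $\pi,\pi'$ be couplings of $\lambda$ and $\mu$ of finite cost, and suppose that all these objects are jointly invariant. If $\pi$ is concentrated on $\{(x,y):x\in V_y\}$, then $\operatorname{cost}(\pi')\ge\operatorname{cost}(\pi)$. Equality holds only if $\pi'$ is concentrated on that set too.*

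**Proof.** Put $\varphi(x)=\psi(x)-|x|^2/2$, so that $\nabla\varphi=D$. By the ergodic theorem, almost surely $D(r\,\cdot)\to0$ weakly in $L^2(B(0,1))$. By Rellich's theorem, the mean oscillation of $\varphi$ on $B(0,r)$ is $o(r)$. Comparing the means on dyadic balls, we find that almost surely, for every $x$,
$$\epsilon_r(x):=r^{-d-1}\int_{B(x,r)}|\varphi-\varphi(x)|\longrightarrow0\qquad(r\to\infty).$$

Work under the Palm measure of $\lambda$ and set $x_0=0$. Successively sample $y_k$ from $\pi(\cdot\,|\,x_k)$ and $x_{k+1}$ from $\pi'(\cdot\,|\,y_k)$. By mass transport, the system seen from $x_k$ is a stationary sequence. In particular $\mathbb P(|x_k|>Lk)\le C/L$. When $|x_k|\le Lk$,
$$|\varphi(x_k)-\varphi(x_0)|\le CLk\big(\epsilon_{2Lk}(x_0)+\epsilon_{2Lk}(x_k)\big).$$
The two terms in parentheses have the same law. Hence $(\varphi(x_k)-\varphi(x_0))/k\to0$ in probability.

The slack $s(x,y)=\psi(x)+\psi^*(y)-x\cdot y$ is nonnegative, and vanishes exactly when $x\in V_y$. Since $s(x_0,y_0)=0$,
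$$s(x_1,y_0)=\varphi(x_1)-\varphi(x_0)+\tfrac12|x_1-y_0|^2-\tfrac12|x_0-y_0|^2 .$$
So $\varphi(x_1)-\varphi(x_0)$ has an integrable negative part. By Birkhoff's theorem and the previous paragraph, its mean is 0. Therefore
$$\operatorname{cost}(\pi')-\operatorname{cost}(\pi)=2\,\mathbb Es(x_1,y_0),$$
which proves both claims. $\square$

**Proof of Theorem 2.** *The tessellation.* The blue points of $\mathbb T_n$, marked by their cell volumes, converge locally in law to $\omega_2$ with independent exponential marks. Normalize $\psi_n(0)=0$. By (12), these convex functions are tight for locally uniform convergence. Pass to a subsequence and a coupling in which the marked points and $\psi_n$ converge almost surely. Call the limit function $\psi$. The limit law is translation invariant, and $\nabla\psi_n\to\nabla\psi$ almost everywhere and locally boundedly.

Hence $\nabla\psi$ takes its values in $\omega_2$, and takes finitely many values on each bounded set. By Fatou's lemma, $\mathbb E|D(0)|^2<\infty$ and $|V_y|\le w_y$. By mass transport, $|V_y|$ and $w_y$ both have Palm mean 1, so they are equal.

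Every site is interior to the convex hull of finitely many other sites. The inequalities coming from those sites bound its cell, and also bound the approximating cells uniformly. So the limit is admissible. Each approximating cell is cut out by finitely many converging half-spaces. Their limiting normals are distinct, because no three Poisson points are collinear. Thus cells, facets and conductances converge, and conductances of non-edges tend to 0.

By Lemma 9, $\eta_r*D(0)\to0$ in probability as $r\to\infty$. So $D(0)$ has mean zero given the invariant $\sigma$-field.

Couple any competing invariant allocation to $T$, conditionally independently given the marked points. Lemma 10, with $\lambda$ Lebesgue measure, shows that it either has larger cost or equals $T$. Taking the competitor to be a copy of $T$ shows that $T$ is a function of the marked points. In particular the tessellation is ergodic, and the convergence holds along the whole sequence. Proposition 7 now gives one-endedness, (d) and (e).

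*The forest.* Fix a finite connected subnetwork of $G$. For large $n$ it corresponds to a subnetwork of the torus network. By Rayleigh monotonicity, the probability that given edges all lie in the torus tree is between its wired and free values for this subnetwork. These values converge with the conductances. The free and wired forests of $G$ agree, so the torus trees converge locally to $\mathfrak F$, jointly with the tessellations and the red points. Lemma 8 now gives (a).

*The matching.* Let $m$ be the matching described in (b). For a site $y$, let $P_y$ be the finite set of sites whose rays pass through $y$. The first edge of $\gamma_y$ is the only edge of $\mathfrak F$ leaving $P_y$. In a coupling with almost sure convergence, the same holds in the torus tree for large $n$. So when that tree is oriented towards a root, this edge points away from $y$ if and only if the root is not in $P_y$.

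Add an $n$th red point, uniform on $\mathbb T_n$. With probability tending to 1 it is not in the cell of any site of $P_y$. The optimal matching of the torus is almost surely unique, so by Lemma 8 it converges locally to $m$. By Fatou's lemma and Theorem 5, $m$ has finite cost.

Let $m'$ be another invariant matching, coupled to our construction conditionally independently given $\omega$. By Lemma 10 its cost is at least that of $m$. If the costs are equal, then $m'$ pairs the red point of each $e\in\mathfrak F$ with an endpoint of $e$, because that point lies in no other cell. Exactly $|P_y|$ edges of $\mathfrak F$ touch $P_y$, so all their red points must be matched into $P_y$. In particular, the point on the edge leaving $P_y$ is matched to $y$. Thus $m'=m$.

Taking $m'$ to be a copy of $m$ shows that $m=m_\omega$ is a factor. This proves (b). We have also shown that the torus configuration and its optimal matching converge jointly in law to $(\omega,m_\omega)$.

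*Extra points.* On the torus, condition a fixed number of specified points to lie in a fixed cube, and denote them by $\xi$. By exchangeability, this biases the configuration by falling factorials of the red and blue counts in the cube. These densities are local and uniformly integrable. By the Mecke formula,
$$\text{the conditioned configuration, $\xi$ and the optimal matching converge in law to }(\omega+\xi,\ \xi,\ m_{\omega+\xi}). \tag{13}$$
Here $m_{\omega+\xi}$ is well defined, since the law of $\omega+\xi$ is absolutely continuous with respect to that of $\omega$.

Apply (13) with $\xi$ the $n$th red point $a$. The root now converges to $T(a)$, and $T(a)\in P_y$ exactly when $y\in\gamma_{T(a)}$. So the limiting orientation is reversed along $\gamma_{T(a)}$ and nowhere else. This proves (c). $\square$

**Proof of Theorem 1.** Uniqueness and the factor property were proved above. Write $\zeta\approx\zeta'$ if $m_\zeta$ and $m_{\zeta'}$ differ in finitely many pairs. By Theorem 2(c), for almost all $a,a'$,
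$$\omega+a\approx\omega+a'\iff T(a)\text{ and }T(a')\text{ lie in the same tree of }\mathfrak F. \tag{14}$$
By absolute continuity, almost sure statements about $\omega$ remain true after adding finitely many points at almost every location, and after conditioning $U$ to be empty.

Let $b$ denote an extra blue point. For almost all $a,b$,
$$\text{if $m_{\omega+a+b}$ pairs $a$ with $b$, then its other pairs form $m_\omega$.} \tag{15}$$
Indeed, on the torus, removing a pair from an optimal matching leaves an optimal matching. The points other than $a,b$ form the torus model of size $n-1$, dilated by a factor tending to 1. Their optimal matching therefore converges to $m_\omega$. Now (15) follows from (13) along a jointly convergent subsequence.

Let $d\le4$. By Theorem 2(c), applied to $\omega+b$, the points $a'$ for which $m_{\omega+a'+b}$ pairs $a'$ with $b$ form a set of positive measure. For almost every such $a'$, Theorem 2(d), (14) and (15) give
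$$\omega+a+b\approx\omega+a'+b\approx\omega .$$
So adding equally many red and blue points preserves the class under $\approx$.

Write $\omega=\zeta+\xi$ and $\omega'=\zeta+\xi'$, where $\zeta$ is the configuration outside $U$. Suppose $\xi$ has $i$ red and $j$ blue points. Let $\xi''$ consist of $j$ red and $i$ blue new uniform points of $U$. Under (1), both $\xi+\xi''$ and $\xi'+\xi''$ have equally many points of each colour. Hence
$$\omega\approx\zeta+\xi+\xi'+\xi''\approx\omega',$$
which proves (i).

Let $d\ge5$. Since $G$ is connected and $\mathfrak F$ is not, some facet separates cells of different trees. By invariance, with positive probability $U$ meets the interiors of two such cells. By (14), for independent uniform $a,a'\in U$ we have $\omega+a\not\approx\omega+a'$ with positive probability.

Form a third configuration by replacing all the points of $\omega+a$ in $U$ by new uniform points of the same colours. If (ii) failed, this configuration would almost surely be equivalent to both $\omega+a$ and $\omega+a'$, a contradiction. $\square$

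**Proof of Corollary 3.** By translation invariance, let the red point move from 0 to a uniform point $a\in B(0,\epsilon)$. By Lemma 8, the number of pairs that change, including the pair of the moved point, is the number of sites on the tree path between the cells of 0 and $a$. By local convergence this tends in law to the corresponding number $N$ in $\mathfrak F$. It is infinite exactly when $T(0)$ and $T(a)$ lie in different trees.

This has probability 0 for $d\le4$. For $d\ge5$ it has positive probability, by invariance and the existence of a facet between two trees. In every dimension $T(0)=T(a)$ with positive probability, and then $N=1$. $\square$

**Remark 11.** The quadratic cost is used for the convexity of the cells, the martingale property of the walk, and Lemma 9. I have not proved the transition for other powers of the distance. For $d=3$ the reassignment chain is still exactly a loop-erased random walk on $G$, but its scaling limit is not determined here.

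**References**

[AL] D. Aldous, R. Lyons, Processes on unimodular random networks, *Electron. J. Probab.* 12 (2007).

[BC] I. Benjamini, N. Curien, Ergodic theory on stationary random graphs, *Electron. J. Probab.* 17 (2012).

[BLPS] I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Uniform spanning forests, *Ann. Probab.* 29 (2001).

[BG] A. Bou-Rabee, E. Gwynne, Random walk on sphere packings and Delaunay triangulations in arbitrary dimension, arXiv:2405.11673.

[CFGMPS] S. Caracciolo, R. Fabbricatore, M. Gherardi, R. Marino, G. Parisi, G. Sicuro, Criticality and conformality in the random dimer model, arXiv:2012.13956.

[CSS] S. Caracciolo, G. Sicuro, A. Sportiello, Spanning trees in the Assignment Problem: two theorems and two conjectures, arXiv:2608.22308.

[EGH] R. Eymard, T. Gallouët, R. Herbin, Finite volume methods, *Handbook of Numerical Analysis* VII (2000).

[GT] M. Goldman, D. Trevisan, Convergence of asymptotic costs for random Euclidean matching problems, *Probab. Math. Phys.* 2 (2021).

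[HJW] A. Holroyd, S. Janson, J. Wästlund, Minimal matchings of point processes, arXiv:2012.07129.

[HPPS] A. Holroyd, R. Pemantle, Y. Peres, O. Schramm, Poisson matching, *Ann. Inst. H. Poincaré Probab. Statist.* 45 (2009).

[Hue] M. Huesmann, Optimal transport between random measures, *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[HMO] M. Huesmann, F. Mattesini, F. Otto, There is no stationary cyclically monotone Poisson matching in 2d, arXiv:2109.13590.

[HS] M. Huesmann, K.-T. Sturm, Optimal transport from Lebesgue to Poisson, *Ann. Probab.* 41 (2013).

[HW] M. Huesmann, A. Wachtel, Asymptotic transportation cost of the optimal matching subject to different boundary conditions, arXiv:2611.17066.

[Hut] T. Hutchcroft, Interlacements and the wired uniform spanning forest, *Ann. Probab.* 46 (2018).

[KMT] J. Kitagawa, Q. Mérigot, B. Thibert, Convergence of a Newton algorithm for semi-discrete optimal transport, *J. Eur. Math. Soc.* 21 (2019).

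[LPS] R. Lyons, Y. Peres, O. Schramm, Markov chain intersections and the loop-erased walk, *Ann. Inst. H. Poincaré Probab. Statist.* 39 (2003).

[NS] C. Newman, D. Stein, Ground-state stability and the nature of the spin glass phase, *Phys. Rev. E* 105 (2022).

[P] R. Pemantle, Choosing a spanning tree for the integer lattice uniformly, *Ann. Probab.* 19 (1991).

[SZ] B. Sturmfels, A. Zelevinsky, Maximal minors and their leading terms, *Adv. Math.* 98 (1993).

[T] Á. Timár, A factor matching of optimal tail between Poisson processes, arXiv preprint (2021).

[X] Y. Xu, Random matching between distinct distributions in two dimensions, arXiv:2610.40509.
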